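# Failure of the Bernstein–von Mises theorem in the Calderón problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** A coefficient $f$ of an elliptic equation is to be inferred from its Dirichlet-to-Neumann map, observed in Gaussian noise of level $\varepsilon$. For the Schrödinger equation it is shown that at every entire potential, every average $\int f\psi$ with an entire weight $\psi>0$ has a finite Cramér–Rao bound. Nevertheless, for range-restricted Gaussian priors of any Sobolev smoothness, with fixed or random amplitude, the posterior of this average concentrates strictly above the true value. Equal-tailed credible intervals of every level therefore have frequentist coverage tending to zero. The same happens to the mean conductivity of a homogeneous body under the standard log-Gaussian prior. For weights given by energy densities, it happens at almost every smooth coefficient for every prior satisfying the usual prior mass condition. The proofs involve a new stability estimate: at entire potentials, an upper bound on the single number $\int f$ makes the Calderón problem Hölder stable.

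## 1. Introduction

Much of the appeal of Bayesian inversion [S10] lies in the error bars that come with the posterior distribution. Whether these are valid confidence statements is a mathematical question. Nickl [N20] answered it positively for the Schrödinger equation with *interior* measurements, by proving a Bernstein–von Mises theorem. He stressed that the proof depends on the good stability of that problem, and asked whether the geometry of other forward maps could make such theorems false.

The positive theory has since been extended to Gaussian priors and to further Hölder stable problems [MNP21, N23]. Nickl and Paternain [NP21] found an obstruction in Darcy's problem, where the Fisher information for many smooth functionals vanishes. That obstruction is already present in the linearised model, and it need not invalidate credible intervals: see [R24, BP24], and [LCH26] for minimax estimation of such functionals. In linear problems, including severely ill-posed ones, a prior rougher than the truth is known to protect coverage [KVZ11, KVZ13].

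The best known non-linear inverse problem is Calderón's, in which only *boundary* measurements are available. Abraham and Nickl [AN19] proved posterior contraction at logarithmic rates for it. Bohr [B23] proved a Bernstein–von Mises theorem for a finite-dimensional model of piecewise constant conductivities. To our knowledge, the literature does not say whether credible intervals can be trusted in the nonparametric model.

This article shows that they cannot. The main result is Theorem 2. At every entire potential, the posterior overestimates the total mass $\int f$, and every other positive entire average, with probability tending to one. This holds however rough or smooth the Sobolev prior is. The Fisher information is positive (Proposition 1), and in the linearised model the corresponding intervals are asymptotically exact (Remark 2). So the obstruction is a non-linear one. Theorem 3 treats conductivities and unbounded priors, and Theorem 4 treats arbitrary priors.

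The mechanism is as follows. A rapid oscillation $h$ acts on the boundary data like a decrease of the potential by $|\nabla\Delta^{-1}h|^2$. A potential that contains such oscillations and fits the data must therefore have excess mass. Theorem 1 turns this into a global inequality. We then show that the posterior does contain such oscillations, because compensating them costs much less prior mass than suppressing them.

Several ingredients have a history.

- The energy identity (4) underlies size estimates and monotonicity methods [KSS97, I98], and the convex formulation in [H23].
- The second order effect of oscillations is the subject of small amplitude homogenisation [T90]. Alessandrini and Cabib [AC08] showed that averages of rough conductivities are unstable.
- Theorem 4 uses the exponential compactness exploited by Mandache [M01].
- Comparing prior masses to bound a posterior from below follows Castillo [C08]. Posterior bias for non-linear functionals at low regularity appears in [CR15].

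The results have limits. For a weight fixed in advance and a non-analytic truth, we prove failure only generically and along a sequence of noise levels. Theorem 2 does not cover priors that adapt to analytic smoothness. In Theorems 3 and 4 the weight is tied to the true coefficient.

## 2. A statistical inverse problem with boundary measurements

### 2.1. The forward map and the data

Let $d\ge2$, let $B$ be the open unit ball of $\mathbb R^d$, and let $\mathcal O$ be the concentric ball of radius $R>1$. The unknown is a bounded function $f$ on $B$. We consider both forms of the Calderón problem.

**(S)** The potential $f\ge0$ is extended by $0$, and $-\Delta u+fu=0$ on $\mathcal O$. We set $\mathcal E_f(u,\varphi)=\int_{\mathcal O}(\nabla u\cdot\nabla\varphi+fu\varphi)$ and $Du=u$.

**(C)** The conductivity $f$, with $\inf f>0$, is extended by $1$, and $\nabla\cdot(f\nabla u)=0$ on $\mathcal O$. We set $\mathcal E_f(u,\varphi)=\int_{\mathcal O}f\nabla u\cdot\nabla\varphi$ and $Du=\nabla u$.

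Let $(g_j)$ be an orthonormal basis of $L^2(\partial\mathcal O)$ of real spherical harmonics, of degrees $l_j$. Let $u^f_j$ be the solution with boundary values $g_j$. The Dirichlet-to-Neumann map is given by $\langle\Lambda_fg_j,g_k\rangle=\mathcal E_f(u_j^f,u_k^f)$. Write $\Lambda_\circ$ for that of the Laplacian. As in [AN19], we observe
$$Y_{jk}=G(f)_{jk}+\varepsilon W_{jk},\qquad G(f)_{jk}=\langle(\Lambda_f-\Lambda_\circ)g_j,g_k\rangle,\tag{1}$$
with independent $W_{jk}\sim N(0,1)$. We shall see that $G(f)\in\ell^2$. The law of $Y$ is denoted by $P_f$, and a prior $\Pi$ has posterior
$$d\Pi(f|Y)\propto\exp\big\{\varepsilon^{-2}\langle Y,G(f)\rangle-\tfrac12\varepsilon^{-2}\|G(f)\|^2\big\}\,d\Pi(f).$$

### 2.2. Basic notation

The true coefficient $f_0\in C^\infty(\bar B)$ is always positive on $\bar B$. In case (C) it equals $1$ near $\partial B$. We write
$$u_j=u_j^{f_0},\qquad\Gamma(f)=G(f)-G(f_0),\qquad N=\log(1/\varepsilon).$$
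An unlabelled norm is the $\ell^2$-norm of a matrix, and $\|\cdot\|_p$ is the $L^p$-norm of a function. For functions, $\langle h,\psi\rangle=\int_Bh\psi$.

If $h$ is a function on $B$, extended by zero, then $v[h]\in H^1_0(\mathcal O)$ solves $-\Delta v=h$, and $\|h\|_{H^{-1}}=\|\nabla v[h]\|_2$. A real function on $\bar B$ is *entire* if it extends holomorphically to $\mathbb C^d$. Polynomials, their exponentials, and Gaussian windows are examples.

### 2.3. Construction of the prior distribution

Let $\alpha>d/2$ and $\nu=\alpha-d/2$. Let $Z$ be a centred Gaussian variable in $C(\bar B)$ whose reproducing kernel Hilbert space $\mathbb H$ is $H^\alpha(B)$, with an equivalent norm. Every Whittle–Matérn field is of this type. Let $\tau>0$ be independent of $Z$. Let $\Phi\in C^\infty(\mathbb R)$ satisfy $\Phi'>0$, and let $I$ be a closed interval on which $\Phi>0$. The prior is the law of
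$$f=\Phi(\theta),\qquad\theta=\tau Z,\qquad\text{conditioned on }\theta(\bar B)\subset I.\tag{2}$$
The choice $\Phi=\exp$, $I=\mathbb R$ is the log-Gaussian prior. A compact $I$ imposes bounds on $f$, as the prior of [N20] does, and allows affine $\Phi$.

**Condition 1.** We have $f_0=\Phi(\theta_0)$, where $\theta_0\in C^\infty(\bar B)$ takes values in the interior of $I$. Moreover, one of the following holds.

(i) The amplitude $\tau$ is a constant.

(ii) We have $\theta_0\not\equiv0$, and $\Pr(t\le\tau\le2t)\ge e^{-C/t^2}$ for some $C$ and all small $t$.

Case (ii) includes inverse gamma, gamma, log-normal and half-Cauchy hyperpriors on $\tau$ or $\tau^2$.

## 3. Information geometry

### 3.1. Score operator and an exact expansion

Fix $\chi\in C_c^\infty(\mathcal O)$ equal to one near $\bar B$. For some $c_0>0$, with $a_j=e^{-c_0l_j}$, and for every $k$,
$$\|u_j\|_{C^k(\bar B)}+\|\chi u_j\|_{C^1(\mathcal O)}+\|\Delta(\chi u_j)\|_\infty\lesssim a_j.\tag{3}$$
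Indeed, the harmonic extension of $g_j$ contains the factor $(|x|/R)^{l_j}$ and satisfies these bounds. Its difference from $u_j$ solves an elliptic problem with a source of size $a_j$ that is smooth on $\bar B$ and zero outside. So (3) follows from $W^{2,p}$-estimates and transmission regularity [McL00, Theorem 4.20]. In case (C) the coefficient is smooth on $\mathcal O$, and all $C^k$-norms of $\chi u_j$ are $O(a_j)$. Note that $O(l^{d-1})$ indices $j$ have $l_j\le l$.

For $h\in L^\infty(B)$ define $V_j[h]\in H_0^1(\mathcal O)$ by
$$\mathcal E_f(V_j[h],\varphi)=\int_Bh\,Du_j\cdot D\varphi\qquad\text{for all }\varphi\in H^1_0(\mathcal O).$$
Put
$$(\mathbb Ih)_{jk}=\int_Bh\,Du_j\cdot Du_k,\qquad Q_f(h,h')_{jk}=\mathcal E_f(V_j[h],V_k[h'])=\int_Bh\,Du_j\cdot DV_k[h'],$$
and $Q_f(h)=Q_f(h,h)$.

For $h=f-f_0$ we have $u_j=u_j^f+V_j[h]$, and solutions are $\mathcal E_f$-orthogonal to $H_0^1(\mathcal O)$. Computing $\mathcal E_f(u_j,u_k)$ in two ways gives
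$$\Gamma(f)=\mathbb Ih-Q_f(h),\qquad h=f-f_0.\tag{4}$$
In case (S), (3) implies for all $f\ge0$ that
$$\|Q_f(h,h')\|\lesssim\|h\|_{H^{-1}}\|h'\|_{H^{-1}}.\tag{5}$$
In case (C), for $f$ uniformly close to $f_0$,
$$\|Q_f(h,h')\|\lesssim\|h\|_2\|h'\|_2,\qquad\|Q_f(h)-Q_{f_0}(h)\|\lesssim\|f-f_0\|_\infty\|h\|_2^2.\tag{6}$$
Applying (4) with the Laplacian as reference operator gives
$$|G(f)_{jk}|\lesssim a_ja_k.\tag{7}$$
This is uniform over bounded sets of $f$, which in case (C) must also be bounded away from zero.

### 3.2. Information bound for linear functionals

By (4), the model is locally asymptotically normal with score operator $\mathbb I$. The Cramér–Rao bound for $\langle f,\psi\rangle$ is
$$\varepsilon^2\sup_h\frac{\langle h,\psi\rangle^2}{\|\mathbb Ih\|^2}.$$
It is finite exactly when there is $w\in\ell^2$ with
$$\psi=\sum_{j,k}w_{jk}\,Du_j\cdot Du_k\quad\text{on }\bar B.\tag{8}$$
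We then call $\psi$ *regular*. Only for such $\psi$ can a Bernstein–von Mises theorem be expected.

The simplest examples are the *energy weights* $\psi=\sum_a|Du^a|^2$, where the $u^a$ are finitely many solutions for $f_0$ with smooth boundary values. In case (S) we take a single solution that is positive on $\bar B$, for instance the one with boundary values $1$. In case (C) we require that the gradients $\nabla u^a$ span $\mathbb R^d$ at every point of $\bar B$. Such families exist by Runge approximation. For $f_0\equiv1$, the choice $u^a=x_a/\sqrt d$ gives $\psi\equiv1$.

For an energy weight, (4) reads
$$\langle f-f_0,\psi\rangle=\langle w,\Gamma(f)\rangle+\mathcal B(f),\qquad\mathcal B(f)=\sum_a\mathcal E_f(u^a-u^a_f,\,u^a-u^a_f)\ge0.\tag{9}$$
Here $u_f^a$ is the solution for $f$ with the same boundary values as $u^a$.

At entire potentials there is a large class of regular weights that does not depend on $f_0$.

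**Proposition 1.** *In case (S), if $f_0$ is entire, then every entire $\psi$ is regular.*

### 3.3. A one-sided Hölder stability estimate

**Theorem 1.** *In case (S), let $f_0$ and $\psi$ be entire and positive on $\bar B$, and let $f_{\max}<\infty$. There are $c,C>0$ such that every measurable $f$ with $0\le f\le f_{\max}$ satisfies*
$$c\,\|f-f_0\|_{H^{-1}}^2\le\int_B(f-f_0)\psi+C\,\|G(f)-G(f_0)\|.\tag{10}$$

No smoothness of $f$ is assumed, and the integral appears without an absolute value.

**Remark 1.** Suppose $f_0\le f_{\max}$. Let $\hat f$ minimise $\int_Bf$, up to $\varepsilon$, subject to $0\le f\le f_{\max}$ and to $|G(f)_{jk}-Y_{jk}|\le\varepsilon N$ for $l_j,l_k\le CN$, with $C$ large. With probability tending to one, $f_0$ is feasible, and then $\|\Gamma(\hat f)\|\lesssim\varepsilon N^d$ by (7). Theorem 1, (4) and (5) give
$$\|\hat f-f_0\|^2_{H^{-1}}+|\langle\hat f-f_0,\psi\rangle|=O_P(\varepsilon N^d)$$
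for all entire $f_0$ and $\psi$. So nearly parametric estimation is possible at the truths of Theorem 2.

This rate cannot be uniform over any class of finite smoothness. The next result is a strong form of a phenomenon found by Ritov and Bickel [RB90].

**Proposition 2.** *In case (S), let $\psi$ be entire and positive on $\bar B$. For all $s\in\mathbb N$, $0<\delta<1$ and $a>0$, and all small $\varepsilon$,*
$$\inf_{T=T(Y)}\ \sup_{\|f-1\|_{C^s}\le\delta}E_f\,|T-\langle f,\psi\rangle|\ge\varepsilon^a.$$

## 4. Failure of the Bernstein–von Mises theorem

**Theorem 2.** *In case (S), let the prior (2) and $f_0$ satisfy Condition 1, with $I$ compact and any $\alpha>d/2$. Suppose that $f_0$ is entire. There is $c>0$ such that for every entire $\psi$ that is positive on $\bar B$, as $\varepsilon\to0$,*
$$\Pi\big(\langle f,\psi\rangle\le\langle f_0,\psi\rangle+\varepsilon^{1-c}\,\big|\,Y\big)=O_{P_{f_0}}\big(\exp(-\varepsilon^{-c})\big).\tag{11}$$

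For energy weights, neither analyticity nor a bound on $f$ is needed.

**Theorem 3.** *In case (S) or (C), assume Condition 1, with $\Phi=\exp$ and with $I$ compact or equal to $\mathbb R$. Then (11) holds for every energy weight $\psi$. In particular, it holds for the mean conductivity when $f_0\equiv1$ and the prior is log-Gaussian with fixed amplitude.*

To treat arbitrary priors we use an arbitrarily small smooth random perturbation of the truth. Let $b_n\in C_c^\infty(B/2)$, $n\ge1$, be $L^2$-normalised copies of one bump function, supported in disjoint balls of radii proportional to $n^{-2}$. Let $U_n$ be independent and uniform on $[-1,1]$. For any $f_*$ as in Section 2.2 and any small $\delta>0$, put
$$f_0=f_*+\delta\sum_ne^{-(\log n)^2}U_nb_n\in C^\infty(\bar B).\tag{12}$$

**Theorem 4.** *In case (S) or (C), let $\varepsilon\to0$ with $\varepsilon^{-2}\in\mathbb N$, and let $\Pi_\varepsilon$ be arbitrary priors on the positive continuous functions on $\bar B$. The following holds for almost every $f_0$ in (12). Suppose that for some $b\in(0,1)$ and all small $\varepsilon$,*
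$$\Pi_\varepsilon\big(\|G(f)-G(f_0)\|\le\varepsilon^b\big)\ge\exp(-\varepsilon^{2b-2}).\tag{13}$$
*Then for every energy weight $\psi$ of $f_0$ and every $a>0$,*
$$\Pi_\varepsilon\big(\langle f,\psi\rangle\le\langle f_0,\psi\rangle+\varepsilon^a\,\big|\,Y\big)\to0\quad\text{in }P_{f_0}\text{-probability}.$$

Condition (13) is the prior mass condition of [GGV00] with an arbitrary polynomial rate. A bound of this form underlies the consistency proof in [AN19].

### 4.1. Consequences for uncertainty quantification

For $0<\beta<1$, let $C_\varepsilon$ be the interval between the posterior quantiles of $\langle f,\psi\rangle$ of orders $\beta/2$ and $1-\beta/2$.

**Corollary 1.** *A) In the settings of Theorems 2, 3 and 4, for every $\beta$,*
$$P_{f_0}(\langle f_0,\psi\rangle\in C_\varepsilon)\to0.$$

*B) In the settings of Theorems 2 and 3, the same is true of every interval of radius $O_P(\varepsilon)$ centred at the posterior mean.*

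*C) Fix a prior and a weight as in Theorem 2, for instance $\psi\equiv1$. Among all $\theta_0\in C^\infty(\bar B)$ with values in the interior of $I$, a residual set satisfies $\liminf_{\varepsilon\to0}P_{f_0}(\langle f_0,\psi\rangle\in C_\varepsilon)=0$ for every $\beta$.*

**Remark 2.** None of this happens after linearisation. Let $Y=J\theta+\varepsilon W$ with $J$ linear, take the prior $\theta=Z$, and let $\theta_0\in\mathbb H$. Consider a non-zero regular functional $\langle J\theta,w\rangle$, and put $A=JJ^*$, with the adjoint taken on $\mathbb H$.

The posterior variance is $\varepsilon^2\langle w,A(A+\varepsilon^2)^{-1}w\rangle$. The posterior mean has variance $\varepsilon^2\|A(A+\varepsilon^2)^{-1}w\|^2$ and bias $-\varepsilon^2\langle(A+\varepsilon^2)^{-1}J\theta_0,w\rangle$. By the spectral theorem the two variances are equivalent and of exact order $\varepsilon^2$, and the bias is $o(\varepsilon)$. So the coverage tends to $1-\beta$, however ill-posed $J$ is.

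## 5. Proofs

### 5.1. Proof of Proposition 1

Let $\mathbb D_\varrho\subset\mathbb C^d$ be the polydisc of radius $\varrho$.

**Step I: Extension of holomorphic solutions.** Suppose $U$ is holomorphic on $\mathbb D_{4dR}$, with $|U|\le1$ and $\Delta U=f_0U$. We claim that $U=\sum_jc_ju_j$ on $\bar B$, with $\|c\|_{\ell^2}\lesssim1$.

By Cauchy's estimates, the Taylor polynomial of $U$ of degree $l-1$ approximates $U$ in $C^1(\bar B)$ to within $C(2R)^{-l}$. On $\partial B$, this polynomial and its normal derivative are orthogonal to the spherical harmonics of degree $l$. Hence the degree $l$ components of the Cauchy data of $U$ are $O((2R)^{-l})$.

Match these data by harmonic functions with radial factors $r^l$ and $r^{2-d-l}$, or $1$ and $\log r$ if $d=2$ and $l=0$. The resulting series converges geometrically on $1\le|x|\le R$. It extends $U|_B$ to a solution of (S) on $\mathcal O$ whose boundary values are bounded in $L^2(\partial\mathcal O)$. This proves the claim.

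It therefore suffices to write $\psi$ as a superposition of products $UU'$ of such solutions, with integrable weight $\sup_{\mathbb D_{4dR}}|U|\,\sup_{\mathbb D_{4dR}}|U'|$. Taking real parts then gives (8).

In what follows $z=x_1+ix_2$, $t=x_1-ix_2$ and $y=(x_3,\dots,x_d)$, so that $\Delta=4\partial_z\partial_t+\Delta_y$.

**Step II: The case $d=2$.** We use Volterra operators as in [V67]. Consider the algebra of power series $\sum c_{ab}z^at^b$ with norm $\sum|c_{ab}|\rho^{a+b}$, where $\rho=16R$. Let $JF=\frac14\int_0^z\int_0^tf_0F$. Then $J(z^at^b)$ is divisible by $z^{a+1}t^{b+1}$, and its norm is at most $C\rho^{a+b}/((a+1)(b+1))$.

Consequently $U_a=\sum_kJ^kz^a$ and $U_b'=\sum_kJ^kt^b$ are solutions, of norms $O(\rho^a)$ and $O(\rho^b)$. Moreover
$$\mathcal S(z^at^b):=U_aU_b'-z^at^b$$
is divisible by $z^{a+1}t^{b+1}$ and has norm at most $C\rho^{a+b}/(1+\min(a,b))$. Thus $\|\mathcal S^k\|\le C^k/k!$, and $1+\mathcal S$ is invertible. The coefficients of $(1+\mathcal S)^{-1}\psi$ give the required expansion $\psi=\sum c_{ab}U_aU'_b$.

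**Step III: Exponential solutions on complex domains.** Let $d\ge3$. We need a holomorphic version of the solutions in [SU87]. Fix a bounded subset of $\mathbb C^d$. We claim that for $\zeta\in\mathbb C^d$ with $\zeta\cdot\zeta=0$ there are holomorphic solutions $e^{\zeta\cdot x}m_\zeta$ on this set, with $m_\zeta\to1$ uniformly as $|\zeta|\to\infty$.

After a real orthogonal change of variables, $\zeta\cdot x=\lambda z$ with $\lambda=|\zeta|/\sqrt2$. The equation becomes $4(\partial_z+\lambda)\partial_tm=(f_0-\Delta_y)m$. For $|z|,|t|\le\varrho$ it is solved by $m=\sum_{k\ge0}J^k1$, where
$$JF(z,t,y)=\frac14\int_{-\varrho}^z\int_0^te^{-\lambda(z-z')}\,[(f_0-\Delta_y)F](z',t',y)\,dt'\,dz',$$
with integration along segments.

The exponential has modulus at most one. Start on $|y_i|\le\varrho+\delta$ and shrink this radius by $\delta/k$ at each of the $k$ applications of $J$. Cauchy's estimates give, for $|y_i|\le\varrho$,
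$$|J^k1|\le4^{-k}\big(C_{f_0}+2dk^2/\delta^2\big)^k\,\frac{(2\varrho)^k\varrho^k}{(k!)^2}.$$
For $\delta=10\varrho\sqrt d$ this is summable, uniformly in $\lambda$ and in the change of variables.

Next, if $z+\varrho=se^{i\phi}$ then $s\le2\varrho\cos\phi$. Hence
$$\int_{-\varrho}^z|e^{-\lambda(z-z')}|\,|dz'|\le\min\{2\varrho\cos\phi,\,(\lambda\cos\phi)^{-1}\}\le\sqrt{2\varrho/\lambda}.$$
So each term with $k\ge1$ tends to zero uniformly as $\lambda\to\infty$. The claim follows by dominated convergence, since $\varrho$ is arbitrary.

**Step IV: Superposition.** Let $T>0$ be large and $\xi\in\mathbb C^d$. As $d\ge3$, there are a real unit vector $e$ and a complex unit vector $e'$ with $e\cdot\xi=e'\cdot\xi=e\cdot e'=0$. Put
$$\zeta_\pm=\xi/2\pm(pe'+qe),\qquad p=T+|\xi|,\qquad q^2=-\xi\cdot\xi/4-p^2\,e'\cdot e'.$$
Then $\zeta_\pm\cdot\zeta_\pm=0$ and $T\le|\zeta_\pm|\le2T+3|\xi|$. All choices can be made measurable in $\xi$.

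Let $\rho=24d^{3/2}R$, and apply Step III on $\mathbb D_{6\rho}$. The resulting solutions $U_\xi^\pm$ satisfy
$$U^+_\xi U^-_\xi=e^{\xi\cdot x}(1+s_\xi),\qquad\sup_{\mathbb D_{4dR}}|U_\xi^+|\,\sup_{\mathbb D_{4dR}}|U_\xi^-|\le C_Te^{\rho|\xi|}.$$
Here $s_\xi\to0$ as $T\to\infty$, uniformly on $\mathbb D_{6\rho}$ and in $\xi$.

Let $\mathcal M$ be the Banach space of complex measures on $\mathbb C^d$ with norm $\int e^{\rho|\xi|}d|\mu|$. Apply in each variable the formula
$$x^n=\frac{n!}{2\pi i}\oint_{|\xi|=n/\rho}e^{\xi x}\xi^{-n-1}d\xi\qquad(n\ge1).$$
This writes any monomial of degree $n$ as $\int e^{\xi\cdot x}d\mu(\xi)$ with $\|\mu\|_{\mathcal M}\le(e\rho)^n$. Summing Taylor series gives a bounded linear map $F\mapsto\mu_F$, from bounded holomorphic functions on $\mathbb D_{6\rho}$ to $\mathcal M$, with $F=\int e^{\xi\cdot x}d\mu_F$ on $\bar B$.

For large $T$, the operator $\mathcal S\mu=\int\delta_\xi*\mu_{s_\xi}\,d\mu(\xi)$ has norm at most $1/2$ on $\mathcal M$. The measure $\mu=(1+\mathcal S)^{-1}\mu_\psi$ then satisfies $\psi=\int U_\xi^+U_\xi^-d\mu(\xi)$ on $\bar B$. ∎

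### 5.2. Proofs of Theorem 1 and Proposition 2

The first lemma says that, at high frequencies, the quadratic term in (4) acts like a potential.

**Lemma 1.** *In case (S), let $0\le f\le f_{\max}$, $h\in L^\infty(B)$ and $v=v[h]$. Then*
$$\|Q_f(h)-\mathbb I(hv)\|\lesssim\|\nabla v\|_2\|v\|_2.$$

*Proof.* Let $b=\chi u_k$. For $\varphi\in H_0^1(\mathcal O)$, integration by parts gives
$$\mathcal E_f(bv,\varphi)-\langle hu_k,\varphi\rangle=\int_{\mathcal O}v\,(2\nabla b\cdot\nabla\varphi+\varphi\Delta b+fb\varphi).$$
By (3), it follows that $\|V_k[h]-bv\|_{H^1}\lesssim a_k\|v\|_2$. Pair this difference with $hu_j$, whose $H^{-1}$-norm is $O(a_j\|\nabla v\|_2)$. ∎

*Proof of Theorem 1.* Take $w$ from Proposition 1, and a smooth extension $\tilde\psi\ge2c>0$ of $\psi$ to $\bar{\mathcal O}$. For $h=f-f_0$ and $v=v[h]$,
$$\langle w,\mathbb I(hv)\rangle=\int_Bhv\psi=\int_{\mathcal O}\tilde\psi|\nabla v|^2+\int_{\mathcal O}v\,\nabla\tilde\psi\cdot\nabla v.$$
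So (4) and Lemma 1 imply
$$\langle h,\psi\rangle+\|w\|\,\|\Gamma(f)\|\ge2c\|\nabla v\|_2^2-C'\|\nabla v\|_2\|v\|_2.\tag{14}$$

Suppose that for every $n$, (10) with this $c$ and with $C=n$ fails at some $f_n$. Then $h_n=f_n-f_0\neq0$ and
$$\|\Gamma(f_n)\|\lesssim\|h_n\|_{H^{-1}}/n\to0.$$
Bounded potentials are determined by their Dirichlet-to-Neumann maps, by [SU87, NSU88] for $d\ge3$ and by [BIY15] for $d=2$. The map $G$ is weak-$*$ continuous on bounded sets of potentials, by (4) and (5) centred at the limit. Hence $h_n\to0$ weak-$*$, and so $\|h_n\|_{H^{-1}}\to0$.

Put $y_n=h_n/\|h_n\|_{H^{-1}}$. By (4) and (5), $\mathbb Iy_n\to0$. Proposition 1 then gives $\langle y_n,P\rangle\to0$ for every polynomial $P$. Polynomials are dense in $H^1(B)$, and $|\langle y_n,\varphi\rangle|\lesssim\|\varphi\|_{H^1(B)}$. Therefore $v[y_n]\to0$ weakly in $H_0^1(\mathcal O)$, and strongly in $L^2$.

This means that $\|v[h_n]\|_2=o(\|\nabla v[h_n]\|_2)$. So (14) implies (10) at $f_n$ for large $n$, a contradiction. ∎

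*Proof of Proposition 2.* Let $f_0\equiv1$ and fix $n\in\mathbb N$. We construct a small inclusion that is invisible in the first $n+1$ angular modes.

Let $q$ be a smooth radial function supported in $1/2<|x|<1$. Let $y_l(\varrho;r,q)\sim\varrho^l$ be the regular radial factor of degree $l$ for the potential $r^2+q$. Consider the equations
$$\int_0^1q(\varrho)\,y_l(\varrho;r,q)\,y_l(\varrho;r,0)\,\varrho^{d-1}d\varrho=0,\qquad0\le l\le n.$$
They hold at $q=0$. At $(q,r)=(0,0)$, their derivatives in $q$ are the linearly independent moments $\int q\varrho^{2l+d-1}d\varrho$. Restrict $q$ to an $(n+2)$-dimensional space on which these moments remain independent. For small $r$, the implicit function theorem gives a solution $q_r$ of norm comparable to $r^{s+3}$.

Put $h=r^{-2}q_r(\cdot/r)$ and $f=1+h$. Then $\|h\|_{C^s}\lesssim r$ and $\|h\|^2_{H^{-1}}\gtrsim r^{2s+4+d}$. By (4), $\Gamma(f)_{jk}=\int_Bh\,u_j^fu_k$. By rotational symmetry and the choice of $q_r$, this vanishes unless $j=k$ and $l_k>n$. For those $k$, (3) and Taylor's formula give $|u_k|\lesssim a_kr^n$ on the support of $h$. Hence $\|\Gamma(f)\|\lesssim r^n$.

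Take $r=\varepsilon^{1/n}$ with $n>2s+4+d$. The Kullback–Leibler divergence between $P_f$ and $P_{f_0}$ is then bounded, while Theorem 1 gives $\langle h,\psi\rangle\gtrsim\varepsilon^{(2s+4+d)/n}$. The two-point lower bound proves the result, as $n$ is arbitrary. ∎

### 5.3. Proofs of Theorems 2 and 3

Let $\Pi_\tau$ be the law of $\tau Z$ at fixed $\tau$, restricted to $\{\theta(\bar B)\subset I\}$ and not renormalised. Up to a positive constant, $\Pi$ is a mixture of these measures. Fix $\tau_1<\infty$ and put
$$(\omega,\gamma)=(2,1)\ \text{ in case (S)},\qquad(\omega,\gamma)=\big(0,\min(1/6,\nu/4)\big)\ \text{ in case (C)}.$$
Steps I to III prove the following lower bound.

**Proposition 3.** *For large $M$ and $M^{-d/2}\le\tau\le\tau_1$,*
$$\Pi_\tau\big(\|\Gamma(f)\|\le C\tau^2M^{-2\nu-\omega-\gamma}\big)\ge\exp(-CM^d\log M).$$

The point is the gain $M^{-\gamma}$. Step IV will show that, at a comparable cost in prior mass, $\mathcal B(f)$ cannot be made this small.

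**Step I: Correction of local moments.** Partition $B$ into the Voronoi cells $\Omega$ of a maximal $1/M$-separated subset $\{x_\Omega\}$ of $(1-1/M)\bar B$. Call this partition $\mathcal P_M$. It has $O(M^d)$ cells, each lying between the balls about $x_\Omega$ of radii $1/(2M)$ and $2/M$.

Fix an integer $k\ge\alpha+3$. Call a function $F$ *balanced* if on each cell it is orthogonal to the polynomials of degree at most $k$. For balanced $F$, the Bramble–Hilbert lemma gives
$$|\langle F,\varphi\rangle|\lesssim M^{-i}\|F\|_2\|\varphi\|_{H^i(B)},\qquad i=1,\dots,k.\tag{15}$$

Fix a non-zero $b\in C_c^\infty(B)$ with $b\ge0$, and put $b_\Omega=b(2M(\cdot-x_\Omega))$. Let $S$ be the span of the functions $b_\Omega P$ with $\deg P\le k$. Then
$$\dim S\lesssim M^d,\qquad\|s\|_{\mathbb H}\lesssim M^\alpha\|s\|_\infty\quad(s\in S).$$

For $\|z\|_\infty+\|p\|_\infty$ small, there is a unique small $s=s(z,p)\in S$ such that
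$$\Phi(\theta_0+z+s)-f_0-p\quad\text{is balanced.}$$
Indeed, this is a separate system of fixed size on each cell. After rescaling the cell, its derivative in $s$ is the matrix of integrals $\int\Phi'(\theta_0+z+s)\,b_\Omega PP'$, with $P,P'$ running through a basis of the polynomials. This matrix is uniformly positive definite. The implicit function theorem therefore applies with uniform constants, and gives
$$\|s(z,p)\|_\infty\lesssim\|z\|_\infty+\|p\|_\infty,\qquad\sup_\Omega|s(z,p)-s(z,p')|\lesssim\frac1{|\Omega|}\int_\Omega|p-p'|.\tag{16}$$

Put $\kappa=\tau M^{-\nu}$, so that $\kappa\ge M^{-\alpha}$. We shall find a space $S'\subset\mathbb H$ of dimension $O(M^d)$ with the following property.

$(\ast)$ *For each continuous $z$ with $\|z\|_\infty\le\kappa$ there is $s\in S'$, with $\|s\|_\infty=o(1)$ and $\|s\|_{\mathbb H}\lesssim\kappa M^\alpha$, such that $f=\Phi(\theta_0+z+s)$ satisfies $\|\Gamma(f)\|\lesssim\kappa^2M^{-\omega-\gamma}$.*

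This implies Proposition 3. To see it, cover the set of all these $s$ by $\exp(CM^d\log M)$ uniform balls of radius $\kappa^2M^{-3}$, with centres $s_i$ in the set. Let $A$ be the event in the proposition, intersected with $\{\theta(\bar B)\subset I\}$. By (4), $\|\Gamma(f)\|$ changes by $O(\kappa^2M^{-3})$ when $s$ is replaced by the nearest centre. So for $C$ large,
$$\{\|z\|_\infty\le\kappa\}\subset\bigcup_i(A-\theta_0-s_i).$$
By (23), the left side has probability at least $e^{-CM^d}$ under the law of $\tau Z$. Hence one of the translates has probability at least $\exp(-CM^d\log M)$. Since $\|\theta_0+s_i\|_{\mathbb H}^2/\tau^2\lesssim M^d$, inequality (24) gives the proposition.

In both cases we begin the proof of $(\ast)$ by putting
$$s_1=s(z,0),\qquad h_1=\Phi(\theta_0+z+s_1)-f_0.$$
Then $h_1$ is balanced and $\|h_1\|_\infty\lesssim\kappa$.

**Step II: Compensation of oscillations for potentials.** Let $v=v[h_1]$. By (15), duality and elliptic regularity,
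$$\|\nabla v\|_2\lesssim\kappa/M,\qquad\|v\|_2\lesssim\kappa/M^2,\qquad\|v\|_\infty\lesssim\kappa.$$
Put $p=h_1v$, $s=s(z,p)$, $f=\Phi(\theta_0+z+s)$ and $h=f-f_0$. By (16),
$$\|s\|_\infty\lesssim\kappa,\qquad\|h-h_1\|_2\lesssim\|p\|_2\lesssim\kappa^2/M^2.$$
Now decompose (4) as
$$\Gamma(f)=\mathbb I(h-p)+\big[\mathbb I(h_1v)-Q_f(h_1)\big]+\big[Q_f(h_1)-Q_f(h)\big].$$
As $h-p$ is balanced, the first term is $O(\kappa M^{-k})=O(\kappa^2M^{-3})$ by (3) and (15). The second is $O(\kappa^2M^{-3})$ by Lemma 1. The third is $O(\kappa^3M^{-3})$ by (5). This proves $(\ast)$ in case (S), with $S'=S$.

**Step III: Compensation of oscillations for conductivities.** Here $\Phi=\exp$. An oscillation now acts like an anisotropic conductivity, so we first restore isotropy by adding laminates.

For a symmetric tensor field $T$ put $\mathbb J(T)_{jk}=\int_Bf_0\,T(\nabla u_j,\nabla u_k)$. The analogue of Lemma 1 is
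$$\big\|Q_{f_0}(f_0y)-\mathbb J(-y\nabla^2v[y])\big\|\lesssim\|y\|_2\|\nabla v[y]\|_2.\tag{17}$$
To prove it, let $v=v[y]$ and $X=\chi\nabla u_k$. On integrating by parts, the second derivatives of $\varphi$ cancel in
$$\int f_0\big(\nabla^2v(X,\nabla\varphi)-\Delta v\,X\cdot\nabla\varphi\big),$$
so this integral is $O(a_k\|\nabla v\|_2\|\nabla\varphi\|_2)$. Hence, with $V_k$ defined at $f=f_0$,
$$\|V_k[f_0y]+X\cdot\nabla v\|_{H^1}\lesssim a_k\|\nabla v\|_2.$$
Pairing the gradient of this function with $f_0y\nabla u_j$ gives (17).

Let $y_1=h_1/f_0$ and $T_1=-y_1\nabla^2v[y_1]$. By (15), $\|\nabla v[y_1]\|_2\lesssim\kappa/M$. By the Calderón–Zygmund inequality, $\|T_1\|_{2d}\lesssim\kappa^2$.

Put $m=M^{2\gamma}$. By Hölder's inequality, the averages of $|T_1|$ over the cells of the coarser partition $\mathcal P_m$ are $O(\kappa^2m^{1/2})$. Let $\lambda=C_1\kappa^2m^{1/2}$ with $C_1$ large. The choice of $\gamma$ ensures that $m^3\le M$ and $\sqrt\lambda\lesssim1/m$.

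Fix finitely many pairwise non-parallel unit vectors $e$ such that the identity matrix is interior to the cone generated by the $e\otimes e$. For $\Omega\in\mathcal P_m$, let $b_\Omega$ be the bump of Step I at scale $1/m$. As $C_1$ is large, there are numbers $|c_{\Omega,e}|\lesssim\sqrt\lambda$ with
$$\int_\Omega T_1+\frac12\sum_ec_{\Omega,e}^2\,e\otimes e\int b_\Omega^2=\lambda|\Omega|\,\mathrm{Id}.\tag{18}$$
Define
$$\ell=\sum_{\Omega\in\mathcal P_m}\sum_ec_{\Omega,e}\,b_\Omega(x)\cos(m^2e\cdot x).$$

Since $-\Delta(m^{-4}\ell)=\ell+O(\sqrt\lambda/m)$, we have $v[\ell]=m^{-4}\ell+O(\sqrt\lambda/m)$ in $H^2$. Hence, up to an error $O(\lambda/m)$ in $L^1$, the tensor $T_\ell=-\ell\nabla^2v[\ell]$ equals
$$\sum_{\Omega,e,e'}c_{\Omega,e}c_{\Omega,e'}\,b_\Omega^2\cos(m^2e\cdot x)\cos(m^2e'\cdot x)\,e\otimes e.$$
The oscillating parts of this sum integrate to $O(\lambda|\Omega|/m)$ over each cell. By (18), the field $T_1+T_\ell-\lambda\,\mathrm{Id}$ therefore has mean zero on each cell of $\mathcal P_m$, up to an $L^1$-error $O(\lambda/m)$. Its $L^1$-norm is $O(\lambda)$. The cells have diameter $O(1/m)$, so (3) gives
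$$\|\mathbb J(T_1+T_\ell)-\mathbb I(\lambda f_0)\|\lesssim\lambda/m.$$

For the cross term, elliptic regularity gives $\|V_k[f_0\ell]\|_{H^2}\lesssim a_k\sqrt\lambda\,m^2$. So (15) yields
$$\|Q_{f_0}(h_1,f_0\ell)\|\lesssim\kappa\sqrt\lambda\,m^2/M\lesssim\lambda/m.$$
Combining the last two displays with (17), we obtain
$$\|Q_{f_0}(h_1+f_0\ell)-\mathbb I(\lambda f_0)\|\lesssim\lambda/m.\tag{19}$$

Finally put $p=f_0(\ell+\lambda)$, $s_2=s(z+\ell,p)$, $f=f_0e^{z+\ell+s_2}$ and $h=f-f_0$. Observe that $s_1=s(z+\ell,p')$ for
$$p'=f_0e^{z+s_1}(e^\ell-1)=p+O(\lambda).$$
By (16), therefore, $s_2=s_1+O(\lambda)$ and $h=h_1+f_0\ell+O(\lambda)$ uniformly. Write
$$\Gamma(f)=\mathbb I(h-p)+\mathbb I(f_0\ell)+\big[\mathbb I(\lambda f_0)-Q_f(h)\big].$$
The first term is $O(\sqrt\lambda M^{-k})$ by (15). The second is smaller than any power of $1/m$, by repeated integration by parts. The third is $O(\lambda/m+\lambda^{3/2})$ by (6) and (19). Altogether
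$$\|\Gamma(f)\|\lesssim\lambda/m\simeq\kappa^2M^{-\gamma}.$$

Moreover $\|\ell\|_{\mathbb H}\lesssim\sqrt\lambda\,m^{2\alpha}\lesssim\kappa M^\alpha$ and $\|s_2\|_\infty\lesssim\kappa$. So $(\ast)$ holds with $s=\ell+s_2$, and with $S'$ spanned by $S$ and the functions $b_\Omega\cos(m^2e\cdot x)$.

**Step IV: Small energy has small prior probability.** Fix an energy weight $\psi$, with $\mathcal B$ as in (9). The next lemma requires no uniform bounds on $f$.

**Lemma 2.** *If $\mathcal B(f)\le1$, then for $\varphi\in C_c^\infty(B)$,*
$$|\langle f-f_0,\varphi\rangle|\lesssim\sqrt{\mathcal B(f)}\,\|\varphi\|_{C^\sigma}.$$
*Here $\sigma=1$ in case (S), and $\sigma>0$ is arbitrary in case (C).*

*Proof.* Let $h=f-f_0$. Extend functions $\varphi_a\in C^1(\bar B)$ to compactly supported functions on $\mathcal O$ of comparable norm. The Cauchy–Schwarz inequality for $\mathcal E_f$ gives
$$\Big|\sum_a\int_Bh\,Du^a\cdot D\varphi_a\Big|=\Big|\sum_a\mathcal E_f(u^a-u_f^a,\varphi_a)\Big|\lesssim\sqrt{\mathcal B(f)}\,\Big(1+\int_Bf\Big)^{1/2}\max_a\|\varphi_a\|_{C^1}.$$
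As $\psi>0$ on $\bar B$, the choice $\varphi_a=u^a$ shows that $\int_Bf\lesssim1$.

In case (S), now take $\varphi_1=\varphi/u^1$. In case (C), let $X$ be the gradient of the Newtonian potential with $\nabla\cdot X=f_0\varphi$. Schauder's estimate gives $\|X\|_{C^1(\bar B)}\lesssim\|\varphi\|_{C^\sigma}$. By the spanning condition, $X=f_0\sum_a\varphi_a\nabla u^a$ with $\|\varphi_a\|_{C^1}\lesssim\|X\|_{C^1}$. Taking the divergence yields $\sum_a\nabla u^a\cdot\nabla\varphi_a=\varphi$. ∎

**Lemma 3.** *For large $L$, $0<t\le\tau_1$ and all $\tau\ge t$,*
$$\Pi_\tau\big(\mathcal B(f)\le t^2L^{-2\nu-\omega-\gamma/2}\big)\le e^{-cL^d}.$$

*Proof.* Take $n\simeq L^d$ disjoint cubes of side $1/L$ in $B$. In each place rescaled copies $\varphi_j$ and $\beta_j$ of two fixed non-negative bumps, with $\beta_j=1$ on the support of $\varphi_j$. Put $A_j=\langle f,\varphi_j\rangle/\langle f_0,\varphi_j\rangle$.

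Apply Lemma 2 to $\sum_j\pm\varphi_j$, with $\sigma=\gamma/8$ in case (C). On the event in question this gives
$$n^{-1}\sum_j|A_j-1|\lesssim tL^{-\nu-\gamma/8}.$$
Hence there is a set $\mathcal J$ of at least $n/2$ indices for which $|A_j-1|\le x:=CtL^{-\nu-\gamma/8}$.

Fix $\mathcal J$ and decompose $\tau Z=\theta'+\sum_{j\in\mathcal J}t_j\beta_j$ as in (25). The density of $(t_j)$ is at most $(CL^\nu/\tau)^{|\mathcal J|}$. Given $\theta'$, the ratio $A_j$ depends on $t_j$ alone.

The values of $t_j$ compatible with $|A_j-1|\le x$ and $\theta(\bar B)\subset I$ lie in an interval of length $O(x)$. For compact $I$ this holds because $\inf_I\Phi'>0$. For $\Phi=\exp$ it holds because $A_j$ is proportional to $e^{t_j}$. Summing over $\mathcal J$ bounds the probability by $2^n(CL^{-\gamma/8})^{n/2}$. ∎

**Step V: Conclusion.** Let $t(M)=\tau$ under Condition 1(i), and $t(M)=M^{-d/2}$ under Condition 1(ii). Define $M$, which is a constant times a negative power of $\varepsilon$, by
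$$t(M)^2M^{-2\nu-\omega-\gamma}=\varepsilon M^{d/2}.$$
Put $E=C_2M^d\log M$ with $C_2$ large. Proposition 3 and Condition 1 give
$$\Pi\big(\|\Gamma(f)\|\le\varepsilon\sqrt E\big)\ge e^{-E}.\tag{20}$$

Let $L=M\log M$ and $r=t(L)^2L^{-2\nu-\omega-\gamma/2}$. For small $\varepsilon$ we have $r\ge\varepsilon M^{d/2+\gamma/3}$. We claim that
$$\Pi(\mathcal B(f)\le r)\lesssim e^{-cL^d}=o(e^{-4E}).\tag{21}$$
For $\tau\ge t(L)$ this is Lemma 3. It remains to consider $\tau<L^{-d/2}$ in case (ii). There $f_0\not\equiv\Phi(0)$, so Lemma 2 with a fixed $\varphi$ shows that $\mathcal B(f)\le r$ forces $\|\theta\|_\infty\ge c'>0$. This event has probability at most $e^{-c/\tau^2}\le e^{-cL^d}$, by the Gaussian tail of $\|Z\|_\infty$.

For Theorem 3, apply Lemma 4 with (20), (21) and the vector $w$ from (9). Outside a set of posterior probability $O_P(e^{-E})$,
$$\langle f-f_0,\psi\rangle\ge r-C\varepsilon\sqrt E\ge r/2.$$
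Since $r/\varepsilon$ and $E$ grow like powers of $1/\varepsilon$, this proves (11).

For Theorem 2, let $\mathcal B$ correspond to the solution with boundary values $1$. By (5), $\mathcal B(f)\lesssim\|f-f_0\|_{H^{-1}}^2$. Apply Lemma 4 with the $O(N^{2d-2})$ coordinate vectors for which $l_j,l_k\le CN$. As $I$ is compact, (7) shows that the other coordinates contribute at most $\varepsilon$ to $\|\Gamma(f)\|$, for $C$ large. So outside a set of posterior probability $O_P(e^{-E})$,
$$\|f-f_0\|_{H^{-1}}^2\gtrsim r,\qquad\|\Gamma(f)\|\lesssim N^{d-1}\varepsilon\sqrt E=o(r).$$
Theorem 1 gives $\langle f-f_0,\psi\rangle\gtrsim r$ there, and (11) follows. ∎

### 5.4. Proof of Theorem 4

Let $\mu$ be the law of (12). For $a>0$ put
$$A(f_0)=\big\{f:\ |\langle f-f_0,b_n\rangle|\le\varepsilon^a\|b_n\|_{C^1}\ \text{ for all }n\le N^{2d}\big\}.$$
The coordinates $\langle f_0,b_n\rangle$ are independent and uniformly distributed. Hence, for every fixed $f$ and small $\varepsilon$,
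$$\mu\{f_0:f\in A(f_0)\}\le\prod_{n\le N^{2d}}C\varepsilon^an^Ce^{(\log n)^2}\le\exp(-aN^{2d+1}/3).\tag{22}$$

By (7), $|G(f_0)_{jk}|\le\sigma_{jk}:=Ca_ja_k$ on the support of $\mu$. Let $\bar P$ be the product of the laws $N(0,\varepsilon^2+\sigma_{jk}^2)$. A Gaussian integration in each coordinate gives
$$\int\Big(\frac{dP_{f_0}}{d\bar P}\Big)^2d\bar P\le\prod_{j,k}(1+\sigma_{jk}^2/\varepsilon^2)^{3/2}\le\exp(CN^{2d-1}).$$
By the Cauchy–Schwarz inequality, Fubini's theorem and (22),
$$\int E_{f_0}\Pi_\varepsilon(A(f_0)|Y)\,d\mu(f_0)\le\exp\big(CN^{2d-1}-aN^{2d+1}/6\big).$$
This is summable over $\varepsilon^{-2}\in\mathbb N$. So for almost every $f_0$ and all rational $a>0$, the posterior probability of $A(f_0)$ tends to zero.

Fix such an $f_0$ and an energy weight. Outside $A(f_0)$, Lemma 2 gives $\mathcal B(f)\gtrsim\varepsilon^{2a}$. Under (13), Lemma 4 with $E=\varepsilon^{2b-2}$ gives $|\langle w,\Gamma(f)\rangle|\lesssim\varepsilon^b$ with posterior probability tending to one. For $2a<b$, (9) then yields $\langle f-f_0,\psi\rangle\gtrsim\varepsilon^{2a}$. The theorem follows since $a$ can be arbitrarily small. ∎

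### 5.5. Proof of Corollary 1

Put $p_\varepsilon(\theta_0)=E_{f_0}\Pi(\langle f-f_0,\psi\rangle\le0\,|\,Y)$. By Markov's inequality, the coverage of $C_\varepsilon$ is at most $2p_\varepsilon(\theta_0)/\beta$. This proves A).

Since $\langle f,\psi\rangle\ge0$, (11) implies that the posterior mean exceeds $\langle f_0,\psi\rangle+\varepsilon^{1-c}/2$ with probability tending to one. This proves B).

For C), note that $\theta_0\mapsto P_{f_0}$ is continuous in total variation and that distribution functions are upper semicontinuous. So $p_\varepsilon$ is upper semicontinuous, and the sets
$$\bigcup_{\varepsilon<1/n}\{\theta_0:p_\varepsilon(\theta_0)<1/n\},\qquad n\in\mathbb N,$$
are open. By Theorem 2 they contain every admissible $\theta_0\not\equiv0$ for which $\Phi(\theta_0)$ is a polynomial. They are therefore dense, and their intersection is residual. ∎

## 6. Appendix

### 6.1. Some facts about Gaussian measures

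The unit ball of $H^\alpha(B)$ has uniform metric entropy $O(t^{-d/\alpha})$ at radius $t$. By [LL99, Theorem 1.2], this implies
$$\Pr(\|Z\|_\infty\le M^{-\nu})\ge e^{-CM^d},\qquad M\ge1.\tag{23}$$
The Cameron–Martin formula and the Cauchy–Schwarz inequality give, for Borel sets $A$ and $s\in\mathbb H$,
$$\Pr(\tau Z+s\in A)^2\le\Pr(\tau Z\in A)\,\exp(\|s\|_{\mathbb H}^2/\tau^2).\tag{24}$$
If $\beta_1,\dots,\beta_n\in\mathbb H$ are linearly independent, then
$$\tau Z=\theta'+\sum_jt_j\beta_j,\tag{25}$$
where $(t_j)$ is centred Gaussian and independent of $\theta'$. Its covariance is $\tau^2$ times the inverse of the Gram matrix of the $\beta_j$ in $\mathbb H$. By Hadamard's inequality, its density is at most $\prod_j(\|\beta_j\|_{\mathbb H}/\tau)$. See [GN16, Chapter 2] for background.

### 6.2. A testing lemma

The following is the argument of [GGV00], restricted to finitely many linear tests. No entropy condition is needed.

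**Lemma 4.** *Suppose that $E=E_\varepsilon\to\infty$ and $\Pi(\|\Gamma(f)\|\le\varepsilon\sqrt E)\ge e^{-E}$. Let $\Pi(A)\le e^{-4E}$, and let $w_1,\dots,w_n$ be unit vectors in $\ell^2$ with $n\le e^E$. Then*
$$\Pi\Big(A\cup\big\{\max_i|\langle w_i,\Gamma(f)\rangle|>6\varepsilon\sqrt E\big\}\,\Big|\,Y\Big)=O_{P_{f_0}}(e^{-E}).$$

*Proof.* Write the posterior in terms of the likelihood ratios $dP_f/dP_{f_0}$. Apply Jensen's inequality on the set $\{\|\Gamma(f)\|\le\varepsilon\sqrt E\}$. The logarithm of the denominator is then at least $-3E/2$ plus a centred normal variable of variance at most $E$. So the denominator exceeds $e^{-2E}$ with probability tending to one.

The event $\{\max_i|\langle w_i,Y-G(f_0)\rangle|\le3\varepsilon\sqrt E\}$ has $P_{f_0}$-probability tending to one. Its $P_f$-probability is at most $e^{-9E/2}$ whenever $\max_i|\langle w_i,\Gamma(f)\rangle|>6\varepsilon\sqrt E$. By Fubini's theorem, the expectation of the numerator on this event is at most $2e^{-4E}$. Markov's inequality completes the proof. ∎

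## References

[AC08] G. Alessandrini, E. Cabib. EIT and the average conductivity. *J. Inverse Ill-Posed Probl.* 16 (2008).

[AN19] K. Abraham, R. Nickl. On statistical Calderón problems. *Math. Stat. Learn.* 2 (2019).

[B23] J. Bohr. A Bernstein–von-Mises theorem for the Calderón problem with piecewise constant conductivities. *Inverse Problems* 39 (2023).

[BIY15] E. Blåsten, O. Imanuvilov, M. Yamamoto. Stability and uniqueness for a two-dimensional inverse boundary value problem for less regular potentials. *Inverse Probl. Imaging* 9 (2015).

[BP24] Y. Baek, K. Papagiannouli. Frequentist coverage of Bayes posteriors in nonlinear inverse problems with Gaussian priors. arXiv:2407.13970.

[C08] I. Castillo. Lower bounds for posterior rates with Gaussian process priors. *Electron. J. Stat.* 2 (2008).

[CR15] I. Castillo, J. Rousseau. A Bernstein–von Mises theorem for smooth functionals in semiparametric models. *Ann. Statist.* 43 (2015).

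[GGV00] S. Ghosal, J. K. Ghosh, A. van der Vaart. Convergence rates of posterior distributions. *Ann. Statist.* 28 (2000).

[GN16] E. Giné, R. Nickl. *Mathematical Foundations of Infinite-Dimensional Statistical Models.* Cambridge University Press, 2016.

[H23] B. Harrach. The Calderón problem with finitely many unknowns is equivalent to convex semidefinite optimization. *SIAM J. Math. Anal.* 55 (2023).

[I98] M. Ikehata. Size estimation of inclusion. *J. Inverse Ill-Posed Probl.* 6 (1998).

[KSS97] H. Kang, J. K. Seo, D. Sheen. The inverse conductivity problem with one measurement: stability and estimation of size. *SIAM J. Math. Anal.* 28 (1997).

[KVZ11] B. Knapik, A. van der Vaart, H. van Zanten. Bayesian inverse problems with Gaussian priors. *Ann. Statist.* 39 (2011).

[KVZ13] B. Knapik, A. van der Vaart, H. van Zanten. Bayesian recovery of the initial condition for the heat equation. *Comm. Statist. Theory Methods* 42 (2013).

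[LCH26] Y. Liu, X. Chang, Q. Hu. Minimax estimation of linear functionals in the Darcy inverse problem. arXiv:2611.01290.

[LL99] W. Li, W. Linde. Approximation, metric entropy and small ball estimates for Gaussian measures. *Ann. Probab.* 27 (1999).

[M01] N. Mandache. Exponential instability in an inverse problem for the Schrödinger equation. *Inverse Problems* 17 (2001).

[McL00] W. McLean. *Strongly Elliptic Systems and Boundary Integral Equations.* Cambridge University Press, 2000.

[MNP21] F. Monard, R. Nickl, G. Paternain. Statistical guarantees for Bayesian uncertainty quantification in nonlinear inverse problems with Gaussian process priors. *Ann. Statist.* 49 (2021).

[N20] R. Nickl. Bernstein–von Mises theorems for statistical inverse problems I: Schrödinger equation. *J. Eur. Math. Soc.* 22 (2020).

[N23] R. Nickl. *Bayesian Non-linear Statistical Inverse Problems.* EMS Press, 2023.

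[NP21] R. Nickl, G. Paternain. On some information-theoretic aspects of non-linear statistical inverse problems. arXiv:2107.09488.

[NSU88] A. Nachman, J. Sylvester, G. Uhlmann. An $n$-dimensional Borg–Levinson theorem. *Comm. Math. Phys.* 115 (1988).

[R24] G. Rømer. Valid credible ellipsoids for linear functionals by a renormalized Bernstein–von Mises theorem. arXiv:2409.10947.

[RB90] Y. Ritov, P. Bickel. Achieving information bounds in non and semiparametric models. *Ann. Statist.* 18 (1990).

[S10] A. Stuart. Inverse problems: a Bayesian perspective. *Acta Numer.* 19 (2010).

[SU87] J. Sylvester, G. Uhlmann. A global uniqueness theorem for an inverse boundary value problem. *Ann. of Math.* 125 (1987).

[T90] L. Tartar. H-measures, a new approach for studying homogenisation, oscillations and concentration effects in partial differential equations. *Proc. Roy. Soc. Edinburgh Sect. A* 115 (1990).

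[V67] I. N. Vekua. *New Methods for Solving Elliptic Equations.* North-Holland, 1967.
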